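# On the rationality of real cubic fourfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finashin and Kharlamov showed that real non-singular cubic fourfolds form 75 coarse deformation classes. We determine which of these classes contain a cubic that is rational over $\mathbb R$: all but two do. One exception is the class with disconnected real locus. In the other, the real locus is the connected manifold $\mathbb{RP}^4\#3(S^1\times S^3)$ and some members are rational over $\mathbb C$, yet no member is rational over $\mathbb R$. The obstruction holds over every subfield of $\mathbb C$: the integral Mukai lattice of a rational cubic fourfold, with its Hodge structure and Galois action, is that of a K3 surface over the same field.

## §1. Introduction

By the classical results of Comessatti and Segre, a real non-singular cubic surface is rational over $\mathbb R$ if and only if its real locus is connected. So four of Klein's five deformation classes consist of rational surfaces, and the fifth contains none.

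For cubic fourfolds, the counterpart of Klein's list is due to Finashin and Kharlamov [FK1], [FK2]. Up to deformations and projective transformations there are 75 classes, and in 74 of them the real locus is connected [FK3]. Here rationality is not a deformation invariant, since a very general cubic fourfold is irrational even over $\mathbb C$ [KKPY]. The question becomes which classes contain a rational cubic.

We show that exactly 73 classes do (Theorem 6.1.1). Besides the disconnected class, one must exclude the class that we call *irregular*. It appears in [FK2, 5.1] as the only class whose invariant primitive lattice has no roots. All its members are irrational over $\mathbb R$, however special they may be. Neither the complex variety nor the real locus accounts for this. Some members are rational over $\mathbb C$, and their real locus is diffeomorphic to that of an $\mathbb R$-rational cubic.

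The obstruction is Theorem 5.2.1. It says that a cubic fourfold rational over a field $\Bbbk\subset\mathbb C$ has the same integral Mukai lattice as some K3 surface over $\Bbbk$, compatibly with the Hodge structures and the Galois actions.

Over $\mathbb C$, a relation of this kind was predicted by Hassett and Kuznetsov, see [H], [AT]. The method is that of the *atoms* of Katzarkov, Kontsevich, Pantev and Yu [KKPY], who also consider non-closed fields. It rests on Iritani's blow-up formula [I4]. Guéré used it to attach a K3 surface to each rational complex cubic, first with rational coefficients [G1] and then, following [OA], on the level of integral transcendental lattices [G2]. To exclude a whole deformation class one needs more, because the transcendental lattice may have rank two. We have to control the Galois action on all integral classes, including the algebraic ones. For threefolds, obstructions to real rationality that go beyond connectedness were obtained from intermediate Jacobians in [BW], [HT].

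We therefore give each atom a lattice, cut out in topological K-theory by the Stokes structure of the quantum connection, as in [GGI], [SaSh]. Compatibility of such lattices with blow-ups was predicted by Iritani. His paper [I3] treats toric blow-ups and contains the idea of gluing by a Riemann–Hilbert problem. Along the exceptional ray, the relevant asymptotics were found by Shen and Shoemaker [ShSh]. For us this compatibility is only a tool, and we derive from [I4] the case that we need.

Section 2 recalls the lattices of real cubics. Section 3 defines the lattices of atoms, and Section 4 follows them through a blow-up. Section 5 produces the K3 surface. Section 6 contains the classification, and Section 7 some concluding remarks.

## §2. Lattices of real cubic fourfolds

**2.1. Coarse deformation classes.** For a non-singular cubic fourfold $X$, let $\mathbb M=H^4(X;\mathbb Z)$, let $h\in\mathbb M$ be the square of the hyperplane class, and put $\mathbb M_0=h^\perp$. The lattice $\mathbb M_0$ is even, of signature $(20,2)$ and discriminant 3.

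If $X$ is real, let $\mathbb M_+^0$ and $\mathbb M_-$ be the eigenlattices of $\operatorname{conj}^*$ in $\mathbb M_0$, and put $\rho=\operatorname{rk}\mathbb M^0_+$. Each eigenlattice has one negative square. The discriminant form of $\mathbb M_-$ is opposite to the 2-primary part of that of $\mathbb M^0_+$. The Lefschetz formula gives $\chi(X(\mathbb R))=2\rho-21$.

**2.1.1. Classification** ([FK1], [FK2, Tables 8–9]). *There are 75 coarse deformation classes. They are distinguished by $\mathbb M^0_+$, and also by $\mathbb M_-$. The lattice $\mathbb M^0_+$ has an orthogonal summand $A_2$ or $-A_1+\langle6\rangle$, unless it is $U+E_6(2)$ or $U(2)+E_6(2)$.* □

The class with $\mathbb M^0_+=U(2)+E_6(2)$ is the *irregular* one.

**2.2. Real points of Hassett divisors.** The divisor $\mathcal C_D$ consists of the cubics whose Hodge classes contain a primitive rank two sublattice of discriminant $D$ containing $h$. It is irreducible [H].

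**2.2.1. Lemma.** *Fix a coarse deformation class. Let $v$ be a primitive vector of $\mathbb M^0_+$ or of $\mathbb M_-$ with $v^2>6$, and let $D$ be the discriminant of the saturation of $\langle h,v\rangle$. Then the class contains a cubic lying in $\mathcal C_D$ and outside any given countable union of proper subvarieties of $\mathcal C_D$. Its rational Hodge classes in degree four can be assumed to be spanned by $h$ and $v$.*

*Proof.* The periods orthogonal to $v$ form a connected complex manifold. The real periods $u_++iu_-$ among them form the fixed locus of an antiholomorphic involution. This locus is non-empty, because $v^\perp$ contains negative vectors of both eigenlattices. So it is not covered by countably many proper analytic subsets.

Since $v$ is neither a 2-root nor a 6-root, a very general point of this locus lies on no mirror. By the surjectivity of the period map and the Torelli theorem, it is the period of a real cubic of the given class [FK2, 3.3 and 4.1.2]. □

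**2.3. Galois actions and the Mukai lattice.** Varieties are smooth and projective, possibly disconnected. Let $H(Y)$ be the even cohomology of $Y$ with complex coefficients. Let $K(Y)\subset H(Y)$ be the image of topological K-theory under the Chern character. It carries a Hodge structure of weight zero and the unimodular Euler form $\chi$, which need not be symmetric.

Fix a field $\Bbbk\subset\mathbb C$, a prime $\ell$ and an embedding $\mathbb Q_\ell\subset\mathbb C$, and put $G=\operatorname{Aut}(\mathbb C/\Bbbk)$. If $Y$ is defined over $\Bbbk$, the action of $G$ on $\bigoplus H^{2i}(Y_{\mathbb C},\mathbb Q_\ell(i))$ gives a linear action on $H(Y)$. It preserves products, Chern classes and Gromov–Witten invariants, and commutes with pull-backs and push-forwards along $\Bbbk$-morphisms. For $\Bbbk=\mathbb R$ it is generated by $\sigma=(-1)^i\operatorname{conj}^*$ on $H^{2i}$.

The *Mukai lattice* $\Lambda(X)$ of a cubic is the unimodular overlattice of $\mathbb M_0+(-A_2)$. The summand $-A_2$ is declared to consist of $G$-invariant Hodge classes. The two possible gluings differ by $-\mathrm{id}$ on this summand. Up to sign, $\Lambda(X)$ is the lattice of Addington and Thomas. By [AT, Proposition 2.3], the classes of $K(X)$ lying in primitive cohomology form exactly $\mathbb M_0$.

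## §3. Lattices of atoms

**3.1. The quantum connection.** Let $n=\dim Y$. Write $\tau\in H(Y)$ as $\tau_0+\tau_2+\tau_+$, where $\tau_+$ has degrees at least 4. The quantum product is given by
$$(a\star_\tau b,c)=\sum_{\beta,m}\frac{e^{\tau_2\cdot\beta}}{m!}\langle a,b,c,\tau_+,\dots,\tau_+\rangle_{0,m+3,\beta}.$$
Let $N_{m,\beta}$ be the norm of the multilinear form $\langle\ \rangle_{0,m+3,\beta}$. We call $Y$ *convergent* if $N_{m,\beta}\le m!\,C^{1+m+\omega\cdot\beta}$ for some constant $C$ and some ample $\omega$.

In that case, let $B_Y$ be the interior of the set where $\sum N_{m,\beta}|e^{\tau_2\cdot\beta}|\,\|\tau_+\|^m/m!$ is finite. This domain is preserved by shrinking $\tau_+$, and its slice $\tau_+=0$ is convex. Hence $B_Y$ and its invariant part $B_Y^G$ are connected. Both contain the large negative multiples of an invariant ample class.

Let $\mu=(\deg-n)/2$. Let $\kappa$ be quantum multiplication by $c_1(Y)+(1-\deg/2)\tau$. The quantum connection is
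$$\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star_\tau,\qquad \nabla_z=z\partial_z-z^{-1}\kappa+\mu .$$
Let $L(\tau,z)$ be its standard fundamental solution in the $\tau$-directions, whose term with $\beta=0$ is $e^{-\tau/z}$. Let $\widehat\Gamma_Y$ be the multiplicative characteristic class associated with $\Gamma(1+x)$, and put $\operatorname{Ch}=(2\pi i)^{\deg/2}\operatorname{ch}$. By [I2] (see also [GGI]), the formula
$$f_a=(2\pi)^{-n/2}L(\tau,z)\,z^{-\mu}z^{c_1(Y)}\,\widehat\Gamma_Y\operatorname{Ch}a$$
identifies $K(Y)\otimes\mathbb C$ with the space of flat sections, and
$$\big(f_a(\tau,e^{-\pi i}z),f_b(\tau,z)\big)=\chi(a,b).\tag{1}$$
For $\tau\in B_Y^G$ this identification commutes with $G$.

**3.2. Stokes decompositions.** A phase $\theta\in\mathbb R$ is *admissible* for $\tau$ if the numbers $\operatorname{Im}(ue^{-i\theta})$ are distinct for distinct eigenvalues $u$ of $\kappa$. Let $V_u(\tau,\theta)$ consist of those $a\in K(Y)\otimes\mathbb C$ for which
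$$e^{u/z}f_a=O(e^{\varepsilon/|z|})\quad\text{as } z\to0,\ \ |\arg z-\theta|\le\pi/2,$$
for every $\varepsilon>0$.

By the splitting lemma [Si], [Ba], on a slightly wider sector $\nabla_z$ can be made block diagonal with respect to the eigenvalues of $\kappa$. The gauge transformation that does this is bounded, as is its inverse. Consequently:

- $K(Y)\otimes\mathbb C=\bigoplus V_u$, and $\dim V_u$ is the multiplicity of $u$;
- the spaces $V_u$ are locally constant in the admissible phase $\theta$;
- if $a=\sum a_u$, then $\log\|f_a\|=\max_{a_u\ne0}\operatorname{Re}(-u/z)+o(1/|z|)$ along each ray of the sector.

Evaluating (1) on the ray $\arg z=\theta+\pi/2$, we get
$$\chi(V_u,V_{u'})=0\quad\text{if}\quad\operatorname{Im}(ue^{-i\theta})<\operatorname{Im}(u'e^{-i\theta}).\tag{2}$$

We call the decomposition *integral* if the lattices $K_u=K(Y)\cap V_u$ are sub-Hodge structures and $K(Y)=\bigoplus K_u$. These lattices, with the form $\chi$, are then called *blocks*. By (2), every sum of blocks is unimodular.

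**3.2.1. Lemma.**

1. *If $(\tau',\theta')$ is close to $(\tau,\theta)$ and both phases are admissible, then $V_u(\tau,\theta)$ is the sum of the spaces $V_{u'}(\tau',\theta')$ with $u'$ close to $u$.*
2. *If the decomposition at $\tau$ is integral for one admissible phase, it is integral for all of them. The blocks $K_u$ for different phases are Hodge isometric, and equivariantly so if $\tau\in B_Y^G$.*

*Proof.* (1) By Gronwall's inequality, parallel transport from $\tau$ to $\tau'$ is $O(e^{\varepsilon/|z|})$, with $\varepsilon\to0$ as $\tau'\to\tau$. Comparing growth on the rays $\arg z=\theta'\pm\pi/2$ gives one inclusion, and the dimensions agree.

(2) Let $\theta_-<\theta_+$ be close to a non-admissible phase $\theta_0$, on its two sides. Let $W$ be the sum of the $V_{u'}$ with $u'$ on the closed ray $u+\mathbb R_{\ge0}e^{i\theta_0}$. For a small fixed $\eta>0$, the space $W$ is characterized by the subexponential growth of $e^{u/z}f_a$ on the two rays $\arg z=\theta_0\pm(\pi/2-\eta)$. So it is the same for $\theta_-$ and $\theta_+$. The same holds for the sum $W'$ over the open ray.

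By (2), the spaces $V_u(\theta_-)$ and $V_u(\theta_+)$ are the left and right orthogonal complements of $W'$ in $W$. Suppose that one of the two decompositions is integral. Then $W'$ and $W$ are spanned by unimodular sub-Hodge structures. Hence both complements meet $K(Y)$ in sub-Hodge structures projecting isomorphically onto the lattice of $W/W'$. The resulting isomorphism between them preserves $\chi$, and it commutes with $G$ if $\tau$ is invariant. Induction along each line parallel to $e^{i\theta_0}$ completes the proof. □

**3.3. Tame varieties.** We call $Y$ *tame* if it is convergent and all its decompositions are integral. A point of $B_Y$, or of $B_Y^G$, is *generic* if the number of eigenvalues of $\kappa$ there is maximal on that domain. The generic points form the complement of a proper analytic subset, which is connected. By Lemma 3.2.1, it is therefore enough to check integrality at one generic point of $B_Y$ for one phase.

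The blocks of a tame variety at a generic point of $B_Y$ are its *atoms*. The blocks at a generic point of $B_Y^G$ are its *$G$-atoms*. By the same lemma, these two finite collections are well defined up to Hodge isometry and equivariant Hodge isometry, respectively.

**3.3.1. Lemma.** *The following connected varieties are tame.*

1. *$\mathbf P^n$ for $n\ge0$, with $n+1$ atoms $\langle1\rangle$.*
2. *A curve or a surface $Y$ with nef canonical class, with the single atom $K(Y)$.*
3. *$C\times\mathbf P^1$, where $C$ is a curve of positive genus, with two atoms $K(C)$.*

*Proof.* For $\mathbf P^n$, convergence is proved in [I1]. At $\tau\in H^2$ the eigenvalues are simple, and by [GGI, §5] the spaces $V_u$ are spanned by the classes of a full exceptional collection.

In case (2), all invariants with $\beta\neq0$ vanish, so $\kappa$ has a single eigenvalue.

In case (3), only the class of the ruling contributes, and convergence is evident. The pull-back of the point class of $C$ generates a nilpotent ideal of codimension two, so $\kappa$ has at most two eigenvalues. At $\tau\in H^2$ it has two, and there the sections $f_a$ are tensor products of those of $C$ and of $\mathbf P^1$. □

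## §4. Blow-ups

**4.1. The formal decomposition.** Let $\iota\colon Z\to Y$ be a smooth subvariety of pure codimension $r$, where $2\le r\le4$. Let $N$ be its normal bundle, with Chern roots $\nu_1,\dots,\nu_r$. Let $\varphi\colon\tilde Y\to Y$ be the blow-up, with exceptional divisor $\jmath\colon E\to\tilde Y$ and projection $\pi\colon E\to Z$. Put $p=-[E]$.

Let $A$ denote an invariant ample class on $Y$, as well as its pull-backs. For $r-1$ consecutive integers $k$, put
$$x_k=\exp\frac{\log q-(2k+1)\pi i}{r-1}.$$
Let $Y'$ be the disjoint union of $Y$ and of one copy of $Z$ for each $k$. The objects attached to $Y'$ are the direct sums of those attached to its components.

**4.1.1. Iritani's theorem** ([I4, Theorem 5.18 and §5.8], [I5]). *There exist a class $\tau^\circ=(\tau_Y,(\varsigma_k))\in H(Y')$ depending on $q$, an invertible formal change of variables $s=(Q,t)\mapsto s'=(Q,t')$ fixing the origin, and an invertible formal series $\Psi(s,z)\colon H(\tilde Y)\to H(Y')$ with the following properties.*

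1. *$\Psi$ transforms the connection of $\tilde Y$ at $\tilde\tau=A\log Q+p\log q+t$ into that of $Y'$ at $\tau'=A\log Q+\tau^\circ+t'$, in the directions $s$, $q$ and $z$. It preserves the pairings $(f(-z),g(z))$.*
2. *$\tau_Y=O(q^{-1})$ and $\varsigma_k=(r-1)x_k-c_1(N)\log x_k+O(x_k^{-1})$. The $O$-terms have degrees at least 4.*
3. *In homogeneous bases, each entry of $\Psi^\circ=\Psi(0,z)$ is a power of $x_k$ times a power series in $z/x_k$. The components of $\Psi^\circ$ satisfy $\Psi^\circ_Y=\varphi_*+O(q^{-1})$ and, with constants $C_k\neq0$ and $0\le l\le r-2$,*
$$\Psi_k^\circ\varphi^*\alpha=C_kx_k^{-r/2}\big(\iota^*\alpha+O(x_k^{-1})\big),$$
$$\Psi_k^\circ\jmath_*(p^l\pi^*\gamma)=-C_kx_k^{l+1-r/2}\big(\gamma+O(x_k^{-1})\big).$$ □

Let $\tilde M(s,z)$ and $M'(s',z)$ be the series $1+O(z^{-1})$, equal to 1 at the origin, for which $\tilde M^{-1}Q^{-A/z}$ and $M'^{-1}Q^{-A/z}$ are flat in the directions $s$ and $s'$. Then
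$$\Psi^\circ\tilde M=M'\Psi,\qquad \tilde M1=1+t/z+\cdots,\qquad M'1=1+t'/z+\cdots.\tag{3}$$
As explained in [I5], these identities recursively determine $\Psi$ and the change of variables from $\tau^\circ$, $\Psi^\circ$ and $M'$. We need two consequences.

First, $Z$ may be disconnected. Blow up its components successively, with separate parameters $q_i$. A class supported on one component, or on its exceptional divisor, restricts to zero on the others. So the steps do not interact at $s=0$, and $\tau^\circ,\Psi^\circ$ are assembled from the contributions of the separate components. By (3), all Taylor coefficients are Laurent polynomials in roots of the $q_i$. We may thus set all $q_i$ equal to $q$.

Second, if $Y$ and $Z$ are defined over $\Bbbk$, then $\tau^\circ$ is invariant, and $\Psi$ and the change of variables are equivariant. Indeed, the formulas for $\tau^\circ$ and $\Psi^\circ$ involve only pull-backs, push-forwards and Chern classes of $N$, and (3) propagates equivariance. This is the argument given in [I5, §3] for the Hodge group.

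**4.2. Convergence.** Fix $q$. At $s=0$ the eigenvalues of $\kappa$ are $0$ and the numbers $(r-1)x_k$. On each summand of $H(Y')$, the operator $\kappa-u$ is cup product with a class of positive degree. Conjugation by $z^\mu$ shows that $\nabla_z$ on this summand is a regular singular system twisted by $e^{-u/z}$.

Hence $\Psi^\circ$ is Borel summable in every admissible direction $\theta$ [Ba]. Its sum $\Psi_\theta$ intertwines the two systems and is asymptotic to $\Psi^\circ$ on a sector of opening greater than $\pi$. Like $\Psi^\circ$, it commutes with $A$. The sums $\Psi_\theta$ and $\Psi_{\theta+\pi}$ differ by $O(e^{-c/|z|})$, with $c>0$, on the rays $\arg z=\theta\pm\pi/2$.

**4.2.1. Lemma.** *Suppose that $M=\tilde M$ or $M=M'$ converges near the origin. For each $\varepsilon>0$, one has $M^{\pm1}=O(e^{\varepsilon/|z|})$ uniformly on some neighborhood of the origin.*

*Proof.* Write $M^{\pm1}=\sum M_j(s)z^{-j}$. Since $M$ intertwines $\nabla_z$ at $s$ with $\nabla_z$ at $0$, it satisfies a linear equation with a double pole at $z=0$. Thus $M^{\pm1}=O(e^{C/|z|})$, and $\|M_j\|\le C_1^{j+1}/j!$.

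The residue $A$ of the connection along $Q=0$ is nilpotent. The recursion for the Taylor coefficients therefore shows that those of order $m$ are polynomials in $1/z$ of degree at most $(2n+1)m$. So $M_j$ vanishes at the origin to order at least $j/(2n+1)$, and the Schwarz lemma gives the claim. □

**4.2.2. Proposition.** *Let $Z$ be convergent. Then $Y$ is convergent if and only if $\tilde Y$ is. In that case the change of variables converges. Moreover, for small $s$ the map $\tilde M^{-1}\Psi_\theta^{-1}M'$ grows at most polynomially in $1/z$ on a sector of opening greater than $\pi$ centered at $\theta$.*

*Proof.* We first compare two notions of convergence. On $\tilde Y$, a class $\beta$ with $N_{m,\beta}\ne0$ satisfies $|p\cdot\beta|\le C(1+m+A\cdot\beta)$. The upper bound follows from the dimension axiom, and the lower one from the ampleness of $CA+p$. On $Y$ and $Z$, the dimension axiom gives $m\le C(1+A\cdot\beta)$. So the bounds of 3.1 imply convergence of the quantum products, and hence of $\tilde M$ and $M'$, near the origin.

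For $\tilde Y$ and $Y$ the converse holds too. The coefficients in question are polynomials in $\tau_+$ and in the exponentials of $\pm\tau_2$, of degree $O(1+m+A\cdot\beta)$. A polynomial of degree $d$ bounded by 1 on a fixed open set has coefficients at most $C^d$.

Now suppose that one of $\tilde M,M'$ converges. Call it $M_0$, call the other $M_1$, and write $s$ for the coordinates in which $M_0$ converges. By (3),
$$\Phi M_0\Phi^{-1}=M_1R,$$
where $\Phi=(\Psi^\circ)^{\pm1}$ and $R$ is an invertible power series in $s,z$.

Cut the unit disc into halves $D_\pm$ by the diameter $\arg z=\theta\pm\pi/2$. Let $\Phi_\pm$ be the Borel sums of $\Phi$ on them, and put $J_\pm=\Phi_\pm M_0\Phi_\pm^{-1}$. By Lemma 4.2.1, on the diameter
$$J_+^{-1}J_-=\Phi_+M_0^{-1}(\Phi_+^{-1}\Phi_-)M_0\Phi_-^{-1}=1+O(e^{-c/2|z|}),$$
uniformly for small $s$.

Let $\Sigma$ be the union of the circle and the diameter. We look for a matrix function $\Xi$, holomorphic off $\Sigma$ with $\Xi(\infty)=1$, such that the function
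$$M_2=\begin{cases}\Xi&\text{outside the disc},\\ J_\pm\Xi&\text{on }D_\pm\end{cases}$$
has no jumps. The jump matrices required of $\Xi$ are $J_\pm$ on the circle and $J_+^{-1}J_-$ on the diameter. They depend holomorphically on $s$ in $L^\infty(\Sigma)$ and equal 1 at $s=0$.

The Cauchy projections are bounded on $L^2(\Sigma)$. So for small $s$ a Neumann series gives a solution, with $\Xi-1$ the Cauchy transform of an $L^2$ density depending holomorphically on $s$. The function $M_2$ is then holomorphic for all $z\neq0$, including $z=\infty$.

We claim that $M_1$ is the Taylor series of $M_2$ in $s$. Suppose that they agree in orders below $j$. The part of order $j$ of the identity $\Xi=J_\pm^{-1}M_2$ reads
$$\Xi_j=(M_2-M_1)_j+(J_\pm^{-1}M_1)_j .$$
The last term is bounded on $D_\pm$, because its asymptotic expansion is $(R^{-1})_j$. The left side is square integrable over the disc. Hence $(M_2-M_1)_j$ has a removable singularity at $0$. It vanishes at $\infty$, so it is zero.

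Thus $M_1$ converges. By (3), so do the change of variables and its inverse. The quantum product on the second side is recovered as $zM_1^{-1}\partial_\alpha M_1$, so it converges as well.

Finally, take $M_0=\tilde M$. Then $\Xi=\Psi_\theta\tilde M^{-1}\Psi_\theta^{-1}M'$ on $D_+$, and a Cauchy transform grows at most polynomially on closed subsectors. Rotating the diameter slightly in both directions gives the last assertion. □

**4.3. The exceptional ray.** From now on take $\arg q=3\pi/4$, and choose those $k$ for which $|\arg x_k|<\pi$. The arguments of the $x_k$ are
$$-\tfrac{\pi}4\ \ (r=2),\qquad \tfrac{7\pi}8,\ -\tfrac\pi8\ \ (r=3),\qquad \tfrac{7\pi}{12},\ -\tfrac\pi{12},\ -\tfrac{3\pi}4\ \ (r=4).$$
The phase $\theta=0$ is admissible.

On each side write $f_a=M^{-1}Q^{-A/z}f_a^\circ(q,z)$. Define a linear isomorphism $T\colon K(\tilde Y)\otimes\mathbb C\to K(Y')\otimes\mathbb C$ by
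$$\Psi_0f_a^\circ=f^\circ_{Ta}.$$
By 4.1.1(3), Borel summation commutes with $q\partial_q$, so $T$ does not depend on $|q|$. We compute it at $z=1$ by letting $|q|\to\infty$.

**4.3.1. Lemma.** *For $a\in K(Y)$ one has $T\varphi^*a=a$. For $b\in K(Z)$, the class $b_{(k)}=\jmath_!(\pi^*b\otimes\mathcal O(k))$ is sent to $\pm b$ in the $k$-th copy of $K(Z)$, with a sign independent of $b$. The map $T$ is an equivariant isomorphism of integral Hodge structures, and $T^{-1}$ is an isometry on each summand.*

*Proof.* **The equation.** At $s=0$, only the multiples of a line in a fibre of $\pi$ contribute. The two-point virtual class of degree $d$ has dimension $n-1+d(r-1)$, and it maps to $E\times_ZE$, of dimension $n+r-2$. So only $d=1$ contributes, and
$$p\star\alpha=p\alpha+q\,\jmath_*\pi^*\pi_*\jmath^*\alpha .$$

Put $\mathsf D=-q\partial_q$. At $z=1$ a flat section satisfies $\mathsf Df=p\star f$. Let $y=\varphi_*f$, $w_l=\pi_*(p^l\jmath^*f)$ and $w=w_0$. The equation gives
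$$w_l=\mathsf D^lw\ \ (l\le r-2),\qquad w_{r-1}=\mathsf D^{r-1}w+qw,\qquad w_r=\mathsf Dw_{r-1}-qc_1(N)w .$$
Since $\prod(p+\nu_i)=0$ on $E$, we obtain
$$\prod_i(\mathsf D+\nu_i)w+\mathsf D(qw)=0,\qquad \mathsf Dy=-\iota_*w .\tag{4}$$
The section is recovered from $y$ and $w$ by
$$f=\varphi^*y-\sum_{l+i+m=r-2}\jmath_*\big(p^l\pi^*(c_i(N)\,\mathsf D^mw)\big).\tag{5}$$

A solution $w$ of (4) is a power series in $q$ whose coefficients are polynomials in $\log q$. It is determined by its term of order $q^0$. For $f_a^\circ$, the term of order $q^0$ is $(2\pi)^{-n/2}q^{-p}\,\widehat\Gamma_{\tilde Y}\operatorname{Ch}a$. We shall also use the formulas
$$\jmath^*\widehat\Gamma_{\tilde Y}=\widehat\Gamma_Z\,\Gamma(1-p)\prod\Gamma(1+p+\nu_i),\qquad \pi_*F(p)=\operatorname*{Res}_{\xi=0}\frac{F(\xi)\,d\xi}{\prod(\xi+\nu_i)},$$
where functions of the $\nu_i$ are expanded in Taylor series. Dependence on $z$ is restored by homogeneity:
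$$f_a^\circ(q,z)=z^{-\mu}z^{\varphi^*c_1(Y)}f_a^\circ(qz^{1-r},1).\tag{6}$$

**The classes $\varphi^*a$.** Put $g(\xi)=\Gamma(1-\xi)\prod\Gamma(\xi+\nu_i)$ and $\gamma=(2\pi)^{-n/2}\widehat\Gamma_Z\,\iota^*\operatorname{Ch}a$. Then, for some constant class $y_\infty$,
$$w=\frac{\gamma}{2\pi i}\int_{\operatorname{Re}\xi=1/2}q^{-\xi}g(\xi)\,d\xi,\qquad y=y_\infty-\iota_*\Big(\frac{\gamma}{2\pi i}\int_{\operatorname{Re}\xi=1/2}q^{-\xi}g(\xi)\frac{d\xi}{\xi}\Big).$$
Indeed, the first integral solves (4), since $\prod(\xi+\nu_i)g(\xi)=-\xi g(\xi+1)$. Its residue at $0$ is the required term of order $q^0$. Comparing the terms of order $q^0$ in $y$, we find
$$y_\infty=(2\pi)^{-n/2}\Big(\varphi_*\widehat\Gamma_{\tilde Y}+\iota_*\big(\widehat\Gamma_Z\operatorname*{Res}_{\xi=0}g(\xi)\,d\xi/\xi\big)\Big)\operatorname{Ch}a .$$

The blow-up formula for multiplicative classes [Fu, §15.4] reads
$$\widehat\Gamma_{\tilde Y}=\varphi^*\widehat\Gamma_Y\cdot\Big(1-\jmath_*\frac{F(p)-1}{p}\Big),\qquad F(\xi)=\Gamma(1-\xi)\prod\frac{\Gamma(1+\xi+\nu_i)}{\Gamma(1+\nu_i)} .$$
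Pushing it forward gives $y_\infty=(2\pi)^{-n/2}\widehat\Gamma_Y\operatorname{Ch}a$.

By Stirling's formula, the two integrals and their $\mathsf D$-derivatives are $O(|q|^{-1/2})$ on closed subsectors of $|\arg q|<(r+1)\pi/2$. By (5) and (6), $\varphi^*a$ lies in $V_0$, so $T\varphi^*a\in K(Y)\otimes\mathbb C$. Moreover $f^\circ_{\varphi^*a}(q,1)\to\varphi^*y_\infty$, while $\tau_Y\to0$ and the $Y$-component of $\Psi_0$ tends to $\varphi_*$. Therefore $T\varphi^*a=a$.

**The classes $b_{(k)}$.** The Riemann–Roch theorem and the reflection formula for $\Gamma$ give
$$\widehat\Gamma_{\tilde Y}\operatorname{Ch}b_{(k)}=2\pi i\,\jmath_*\Big(\widehat\Gamma_Z\operatorname{Ch}b\cdot e^{(2k+1)\pi ip}\,\frac{\prod\Gamma(1+p+\nu_i)}{\Gamma(1+p)}\Big).$$
Write $x=x_k$. For $j=0,1$ consider the Meijer functions
$$I_j=\frac1{2\pi i}\int_{\operatorname{Re}\xi=1/2}x^{-(r-1)\xi}\,\frac{\prod\Gamma(\xi+\nu_i)}{\Gamma(\xi+j)}\,d\xi .$$
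The same comparison of the terms of order $q^0$ gives
$$w=C\,\widehat\Gamma_Z\operatorname{Ch}b\cdot I_0,\qquad y=-C\,\iota_*(\widehat\Gamma_Z\operatorname{Ch}b\cdot I_1),$$
with a scalar $C\ne0$.

By the Barnes expansion [Lu, §5.7, Theorem 5],
$$I_j=\mathrm{const}\cdot e^{-(r-1)x}\,x^{c_1(N)+1-j-r/2}\,\big(1+O(x^{-1})\big),$$
where the constant is a non-zero number depending only on $r$. This holds on closed subsectors of $|\arg x|<3\pi/2$ for $r=2,3$, and of $|\arg x|<4\pi/3$ for $r=4$. It may be differentiated in $x$ and in the parameters.

These ranges contain $[\arg x_k-\pi/2,\arg x_k+\pi/2]$. By (5) and (6), $b_{(k)}$ lies in $V_{(r-1)x_k}$. So $Tb_{(k)}$ is a class $b'$ in the $k$-th copy of $K(Z)\otimes\mathbb C$. By (5) and 4.1.1(3),
$$\Psi_0f^\circ_{b_{(k)}}=C'e^{-(r-1)x}x^{c_1(N)}\big(\widehat\Gamma_Z\operatorname{Ch}b+o(1)\big)$$
with a scalar $C'$. On the other hand, $f_{b'}^\circ=(2\pi)^{-(n-r)/2}e^{-\varsigma_k}\widehat\Gamma_Z\operatorname{Ch}b'$. By 4.1.1(2), we get $b'=cb$ with a scalar $c$ independent of $b$.

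On the ray $\arg z=\pi/2$, the map $\Psi_0$ preserves the pairing up to $O(z^\infty)$. Hence, by (1), $T$ preserves $\chi$ on each $V_u$. The self-intersection formula gives $\chi(b_{(k)},e_{(k)})=\chi(b,e)$ for $b,e\in K(Z)$. Therefore $c^2=1$.

**Conclusion.** The images of the summands of $K(Y')$ under $T^{-1}$ are unimodular sublattices of $K(\tilde Y)$. They are semiorthogonal by (2). Their sum is thus unimodular and of full rank, so it is $K(\tilde Y)$. The maps $a\mapsto\varphi^*a$ and $b\mapsto b_{(k)}$ are equivariant morphisms of Hodge structures. □

**4.4. The atoms of a blow-up.**

**4.4.1. Proposition.** *Let $Z$ be tame. Then $Y$ is tame if and only if $\tilde Y$ is. In that case the atoms of $\tilde Y$ are those of $Y$ together with $r-1$ copies of those of $Z$. If $Y$ and $Z$ are defined over $\Bbbk$, the same holds for $G$-atoms.*

*Proof.* By Proposition 4.2.2, both varieties are convergent as soon as one is. Take $s$ small with $Q>0$, so that $\tilde\tau\in B_{\tilde Y}$ and $\tau'\in B_{Y'}$.

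The map $\tilde M^{-1}\Psi_0^{-1}M'$ sends $f_{Ta}$ to $f_a$ and has polynomial growth. Therefore $TV_u(\tilde\tau,\theta)=V_u(\tau',\theta)$ for admissible $\theta$ close to $0$. The eigenvalues belonging to different summands of $Y'$ remain distinct, so each $V_u(\tau',\theta)$ lies in one summand.

For fixed $Q$, the map $t\mapsto t'$ is locally biholomorphic. By equivariance, so is its restriction to the invariant subspaces. We can thus make $\tilde\tau$ and $\tau'$ simultaneously generic, either in the whole domains or in their invariant parts. It remains to apply Lemma 4.3.1. □

We use weak factorization in the following form [AKMW]. Over a field of characteristic zero, a birational map between smooth projective varieties is a composite of blow-ups and blow-downs of smooth projective varieties along smooth irreducible centers defined over that field.

**4.4.2. Corollary.** *Complex varieties of dimension at most two and complex rational fourfolds are tame. Each of their atoms is $\langle1\rangle$, or $K(C)$ for a curve of positive genus, or $K(S)$ for a surface with nef canonical class.*

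*Proof.* Every connected surface is birational to one listed in Lemma 3.3.1. Apply weak factorization and Proposition 4.4.1, first to surfaces and then to fourfolds birational to $\mathbf P^4$. □

## §5. The associated K3 surface

**5.1. Blocks of K3 type.** A block is *of K3 type* if the form $\chi$ on it is symmetric, even, and of signature $(20,4)$.

**5.1.1. Lemma.** *Let $Y$ be as in Corollary 4.4.2. A block of K3 type at a point $\tau$ remains a single block at all nearby points. If $Y$ is connected of dimension at most two and has such a block, then $Y$ is birational to a K3 surface.*

*Proof.* At a nearby generic point, the block splits into a semiorthogonal sum of atoms. Since $\chi$ is symmetric and even, the sum is orthogonal and each summand is symmetric and even.

This excludes $\langle1\rangle$ and $K(C)$. On $K(S)$, the form $\chi$ is symmetric only if $K_S$ is numerically trivial. Enriques surfaces are excluded by $\chi(\mathcal O,\mathcal O)=1$. Abelian and bielliptic surfaces give signature zero. So one summand comes from a K3 surface, and, having rank 24, it is the whole block.

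For the last assertion, note that the atoms of a surface other than $\langle1\rangle$ are birational invariants, by Proposition 4.4.1. □

**5.1.2. Lemma.** *Let $X$ be a cubic fourfold over $\Bbbk$ that is rational over $\mathbb C$. Then $\Lambda(X)$ is a $G$-atom of $X$.*

*Proof.* Take $\tau\in B_X$ proportional to the hyperplane class. By [Be], the operator $\kappa$ has three simple non-zero eigenvalues and the eigenvalue $0$ of multiplicity 24. Quantum multiplication by the hyperplane class kills primitive cohomology. Hence $f_a$ is constant for $a\in\mathbb M_0$, and the block $K_0$ contains $\mathbb M_0$.

Let $X_0$ be a general cubic containing two disjoint planes. Its blow-up along the planes is the blow-up of $\mathbf P^2\times\mathbf P^2$ along a K3 surface, the intersection of divisors of bidegrees $(1,2)$ and $(2,1)$. By Proposition 4.4.1, $X_0$ has an atom of K3 type. For reasons of rank, this atom is its block $K_0$. The quantum connection and the lattice $K(X)$ are deformation invariant, so the block $K_0$ of $X$ is of K3 type too.

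The orthogonal complement of $\mathbb M_0$ in $K_0$ is even and negative definite, of rank 2 and discriminant 3. So it is $-A_2$. It consists of polynomials in the hyperplane class, which are invariant Hodge classes. Thus $K_0\cong\Lambda(X)$. By Lemma 5.1.1, this block persists at nearby generic points of $B_X^G$. □

**5.2. The obstruction to rationality.**

**5.2.1. Theorem.** *If a non-singular cubic fourfold $X$ over $\Bbbk\subset\mathbb C$ is rational over $\Bbbk$, then there exist a K3 surface $S$ over $\Bbbk$ and a $G$-equivariant isometry of integral Hodge structures $\Lambda(X)\cong K(S)$.*

*Proof.* Factor a birational map $X\dashrightarrow\mathbf P^4$ over $\Bbbk$. By Proposition 4.4.1, each $G$-atom of $X$ is a $G$-atom of $\mathbf P^4$ or of one of the centers. Since $K(\mathbf P^4)$ has rank 5, Lemma 5.1.2 shows that $\Lambda(X)$ is a $G$-atom of a center $Z$.

The group $G$ permutes the components of $Z_{\mathbb C}$ transitively. So each block at an invariant point has a non-zero part in each component. If there were several components, adding to $\tau$ a small multiple of the unit of one of them would split the block. This contradicts Lemma 5.1.1. Therefore $Z_{\mathbb C}$ is connected, and by the same lemma it is birational to a K3 surface.

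The minimal model $S$ of $Z$ is then a K3 surface over $\Bbbk$, and $Z$ is obtained from it by blowing up closed points. By Proposition 4.4.1, the $G$-atoms of $Z$ are $K(S)$ and the positive definite lattices of these points. Hence $\Lambda(X)\cong K(S)$. □

For a real K3 surface, let $\mathbb L_\pm$ denote the eigenlattices of $\operatorname{conj}^*$ in $H^2(S;\mathbb Z)$.

**5.2.2. Corollary.** *If a real cubic fourfold is rational over $\mathbb R$, then $\mathbb M_-\cong-\mathbb L_+$ for some real K3 surface.*

*Proof.* These two lattices are the $(-1)$-eigenlattices of $\sigma$ in $\Lambda(X)$ and in $K(S)$. □

## §6. Rationality in the deformation classes

**6.1. The main statement.**

**6.1.1. Theorem.** *Exactly 73 of the 75 coarse deformation classes of real non-singular cubic fourfolds contain a cubic rational over $\mathbb R$. The two exceptions are:*

1. *the class with $\mathbb M^0_+=U(2)+A_2+E_8(2)$, whose real locus is $\mathbb{RP}^4\sqcup S^4$;*
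2. *the irregular class, with $\mathbb M^0_+=U(2)+E_6(2)$, whose real locus is $\mathbb{RP}^4\#3(S^1\times S^3)$.*

*The irregular class contains cubics rational over $\mathbb C$. Its real locus is diffeomorphic to that of a cubic rational over $\mathbb R$.*

The proof occupies the rest of this section.

**6.2. The irregular class contains no rational cubic.** Here $\mathbb M_-$ has signature $(13,1)$. Its discriminant group is $(\mathbb Z/2)^8$, and its discriminant form takes integer values.

Suppose that some cubic of this class is rational over $\mathbb R$, and let $S$ be the surface given by Corollary 5.2.2. Then $\mathbb L_-=\mathbb L_+^\perp$ has signature $(2,6)$. Its discriminant group is again $(\mathbb Z/2)^8$, with an integer-valued form.

Since $\mathbb L_-$ has rank 8, it is of the form $\mathbb L'(2)$ with $\mathbb L'$ unimodular. Integrality of the discriminant form means that $\mathbb L'$ is even. But the signature of an even unimodular lattice is divisible by 8, whereas that of $\mathbb L'$ is $2-6=-4$. This is a contradiction.

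**6.3. Construction of rational cubics.** We use cubics of discriminant 26.

**6.3.1. Septic scrolls** ([H], [FV], [RS1, §2]). *For a general $X\in\mathcal C_{26}$, the variety of lines $F(X)$ is the Hilbert square of a K3 surface $S$. Let $\Delta\to S$ be its exceptional divisor. The lines in the fibre over a general point of $S$ sweep out a three-nodal scroll of degree seven. The quintics singular along this scroll define a birational map $X\dashrightarrow\mathbf P^4$.* □

**6.3.2. Lemma.** *For every class other than the irregular one, there is $v\in\mathbb M^0_+$ with $v^2=78$ and $v\cdot\mathbb M^0_+\subset3\mathbb Z$.*

*Proof.* We go through the list in 2.1.1.

- A summand $A_2$ contains $3A_2^*$. This lattice has the form $6(a^2+ab+b^2)$, which takes the value 78 at $(3,1)$.
- In a summand $-A_1+\langle6\rangle$, take $v=(3,4)$.
- In $U+E_6(2)$, take $v=3u+3e$, where $u\in U$ has square 6 and $e$ is a minimal vector of $E_6^*$. Then $v^2=54+24$. □

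Such a vector $v$ is primitive. Since $2\mathbb M_0\subset\mathbb M_+^0+\mathbb M_-$, we have $v\cdot\mathbb M_0\subset3\mathbb Z$. So one of $(h\pm v)/3$ lies in $\mathbb M$, and the saturation of $\langle h,v\rangle$ has discriminant $3\cdot78/9=26$. By Lemma 2.2.1, the class contains a real cubic $X$ to which 6.3.1 applies and all of whose Hodge classes are $\sigma$-invariant.

The Abel–Jacobi map $H^4(X;\mathbb Z)\to H^2(F(X);\mathbb Z)$ is an isomorphism of Hodge structures, and an anti-isometry on primitive parts [BD]. It commutes with $\sigma$, so $\sigma$ acts trivially on the Picard group of $F(X)$. The divisor $\Delta$ is the only effective divisor in its class, so it is real. Since $S$ is not uniruled, the ruling $\Delta\to S$ is unique. Thus $S$ inherits a real structure.

We have $H^2(F(X);\mathbb Z)=H^2(S;\mathbb Z)+\mathbb Z\cdot[\Delta]/2$. This splitting is equivariant, because on the first summand restriction to $\Delta$ is twice the pull-back from $S$. Therefore $\mathbb L_+\cong-\mathbb M_-$.

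By Nikulin's classification [N, §3.10], $S(\mathbb R)$ is empty only if $-\mathbb L_+\cong U(2)+E_8(2)$. This is the lattice $\mathbb M_-$ of the class (1). In the remaining 73 classes, $S(\mathbb R)$ is non-empty, hence Zariski dense. A general real point of $S$ gives a real scroll. The quintics singular along it form a real linear system, which defines a birational map $X\dashrightarrow\mathbf P^4$ over $\mathbb R$.

**6.4. The two exceptional classes.** There are cubics with real locus $\mathbb{RP}^4\sqcup S^4$ [FK2, 8.3]. The number of real components is a birational invariant, so their class contains no $\mathbb R$-rational cubic. By 6.3, it is one of the classes (1) and (2). Its Euler characteristic is 3, so $\rho=12$ and it is the class (1).

By [FK3], every connected real locus has the form $\mathbb{RP}^4\#i(S^2\times S^2)\#j(S^1\times S^3)$. Here $i=(\rho-d)/2$ and $j=(22-\rho-d)/2$, where $d$ is the rank of the discriminant group of $\mathbb M_-$. The irregular class has $\rho=d=8$, so $(i,j)=(0,3)$. The class with $\mathbb M^0_+=-A_1+\langle6\rangle+6A_1$ has the same $\rho$ and $d$, and by 6.3 it contains $\mathbb R$-rational cubics.

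Finally, Nikulin's uniqueness theorem for indefinite 2-elementary lattices gives $\mathbb M_-\cong U(2)+3D_4$ for the irregular class. Let $v$ be the sum of a vector of square 12 in $U(2)$ and a root of $D_4$. Then $\langle h,v\rangle$ has the square-free discriminant 42. By Lemma 2.2.1, the irregular class contains a general member of $\mathcal C_{42}$. Such a cubic is rational over $\mathbb C$ by [RS2]. This completes the proof of Theorem 6.1.1. □

## §7. Concluding remarks

**7.1. Pure deformation classes.** A cubic and its mirror image are isomorphic over $\mathbb R$. So Theorem 6.1.1 also answers the question for each of the 93 pure deformation classes of [FK4].

**7.2. Real cubics and real K3 surfaces.** The classification in [FK1] nearly coincides with that of real K3 surfaces. Corollary 5.2.2 gives this coincidence a birational meaning. An $\mathbb R$-rational cubic shares its eigenlattice with a real K3 surface, and such a surface is birational to a center in every weak factorization of every birational parametrization. The irregular class is the only class for which no K3 surface with the required eigenlattice exists.

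**7.3. Open questions.** Theorem 5.2.1 gives a necessary condition only. The disconnected class contains cubics that satisfy it, with $S(\mathbb R)$ empty, and according to [OA] it is insufficient over $\mathbb C$ as well. We do not determine which individual cubics in the 73 classes are rational. The proof depends on the centers having dimension at most two, so it does not decide whether a cubic of the irregular class can be stably rational over $\mathbb R$.

## References

[AKMW] D. Abramovich, K. Karu, K. Matsuki, J. Włodarczyk, *Torification and factorization of birational maps*, J. Amer. Math. Soc. 15 (2002).

[AT] N. Addington, R. Thomas, *Hodge theory and derived categories of cubic fourfolds*, Duke Math. J. 163 (2014).

[Ba] W. Balser, *Formal Power Series and Linear Systems of Meromorphic Ordinary Differential Equations*, Springer, 2000.

[Be] A. Beauville, *Quantum cohomology of complete intersections*, Mat. Fiz. Anal. Geom. 2 (1995).

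[BD] A. Beauville, R. Donagi, *La variété des droites d'une hypersurface cubique de dimension 4*, C. R. Acad. Sci. Paris 301 (1985).

[BW] O. Benoist, O. Wittenberg, *The Clemens–Griffiths method over non-closed fields*, Algebr. Geom. 7 (2020).

[FV] G. Farkas, A. Verra, *The universal K3 surface of genus 14 via cubic fourfolds*, arXiv:1607.08260.

[FK1] S. Finashin, V. Kharlamov, *Deformation classes of real four-dimensional cubic hypersurfaces*, arXiv:math/0607137.

[FK2] S. Finashin, V. Kharlamov, *On the deformation chirality of real cubic fourfolds*, arXiv:0804.4882.

[FK3] S. Finashin, V. Kharlamov, *Topology of real cubic fourfolds*, arXiv:0906.1480.

[FK4] S. Finashin, V. Kharlamov, *Chirality of real non-singular cubic fourfolds and their pure deformation classification*, arXiv:1905.09032.

[Fu] W. Fulton, *Intersection Theory*, Springer, 1984.

[GGI] S. Galkin, V. Golyshev, H. Iritani, *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures*, Duke Math. J. 165 (2016).

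[G1] J. Guéré, *On the irrationality of cubic fourfolds*, arXiv:2603.04518.

[G2] J. Guéré, *Integral Hodge structures and atoms of fourfolds*, arXiv:2610.40811.

[H] B. Hassett, *Special cubic fourfolds*, Compositio Math. 120 (2000).

[HT] B. Hassett, Yu. Tschinkel, *Rationality of complete intersections of two quadrics over nonclosed fields*, Enseign. Math. 67 (2021).

[I1] H. Iritani, *Convergence of quantum cohomology by quantum Lefschetz*, J. Reine Angew. Math. 610 (2007).

[I2] H. Iritani, *An integral structure in quantum cohomology and mirror symmetry for toric orbifolds*, Adv. Math. 222 (2009).

[I3] H. Iritani, *Global mirrors and discrepant transformations for toric Deligne–Mumford stacks*, arXiv:1906.00801.

[I4] H. Iritani, *Quantum cohomology of blowups*, arXiv:2307.13555.

[I5] H. Iritani, *Notes on the decomposition theorem for blowups*, arXiv:2604.10028.

[KKPY] L. Katzarkov, M. Kontsevich, T. Pantev, T. Y. Yu, *Birational invariants from Hodge structures and quantum multiplication*, arXiv:2508.05105.

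[Lu] Y. L. Luke, *The Special Functions and Their Approximations*, Vol. I, Academic Press, 1969.

[N] V. V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).

[OA] OpenAI, *Irrational cubic fourfolds with geometric K3 categories*, preprint, 2026, github.com/openai/math.

[RS1] F. Russo, G. Staglianò, *Explicit rationality of some cubic fourfolds*, arXiv:1811.03502.

[RS2] F. Russo, G. Staglianò, *Trisecant flops, their associated K3 surfaces and the rationality of some cubic fourfolds*, J. Eur. Math. Soc. 25 (2023).

[SaSh] F. Sanda, Y. Shamoto, *An analogue of Dubrovin's conjecture*, Ann. Inst. Fourier 70 (2020).

[ShSh] Y. Shen, M. Shoemaker, *Quantum spectrum and Gamma structure for standard flips*, arXiv:2502.08762.

[Si] Y. Sibuya, *Simplification of a system of linear ordinary differential equations about a singular point*, Funkcial. Ekvac. 4 (1962).
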